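\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm}
\usepackage{amsfonts,amssymb}

\newtheorem{conj}{Conjecture}[section]
\newtheorem{theo}[conj]{Theorem}
\newtheorem{prop}[conj]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{On the growth of parallel sets in the presence of barriers: a proof of Bressan's fire conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A fire spreads in the plane at unit speed while a barrier is built at speed $\sigma$. Bressan showed in {\it Differential inclusions and the control of forest fires} (J. Differential Equations 243 (2007), 179-207) that the fire can be confined when $\sigma>2$, and he conjectured that this is impossible when $\sigma\le 2$. We prove this conjecture for arbitrary barriers, by establishing an inequality of Brunn-Minkowski type for the burned set.
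\end{abstract}

\section{Introduction}

We begin with the model, which is due to Bressan \cite{B07}. A fire starts on a non-empty bounded open set $A\subset\R^2$ and spreads at unit speed in every direction. If nothing stops it, it covers at time $t$ the parallel set $A+tB_2^2$, where $B_2^2$ is the closed unit disc. A \textit{strategy of speed $\sigma$} is a family $(\Gamma(t))_{t\ge0}$ of subsets of $\R^2$ such that
$$
\Gamma(s)\subset\Gamma(t)\quad\mbox{and}\quad \H^1(\Gamma(t))\le\sigma t\qquad\mbox{for all } 0\le s\le t,
$$
where $\H^1$ is the one-dimensional Hausdorff outer measure. The set $\Gamma(t)$ is the barrier built by time $t$. It is usually required to be rectifiable, but we shall not need this. A \textit{trajectory} is a $1$-Lipschitz map $x:[0,s]\to\R^2$ such that $x(0)\in A$ and $x(\tau)\notin\Gamma(\tau)$ for all $\tau\in[0,s]$. The \textit{burned set} at time $t$ is
$$
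R(t)=\{x(s)\,;\ 0\le s\le t,\ x:[0,s]\to\R^2 \mbox{ is a trajectory}\}.
$$
The strategy \textit{blocks the fire} if $\bigcup_{t\ge0}R(t)$ is bounded.

Bressan \cite{B07} proved that a blocking strategy exists for every $\sigma>2$ and that there is none for $\sigma\le1$. He proposed the following answer for the remaining speeds and offered a prize for a solution \cite{B11}.

\begin{conj}[Bressan]\label{conj}
If $\sigma\le2$, then no strategy of speed $\sigma$ blocks the fire.
\end{conj}

The best general result that we know is due to Bressan and Talamini \cite{BT}, who ruled out the speeds $\sigma\le1.6262\ldots$; see also Schmidt \cite{S}. Sharp thresholds are known in special situations. A barrier which is a simple closed curve needs $\sigma>2$, see \cite{B07,BT}. For spiral barriers the threshold is $2.614\ldots$, by the constructions of \cite{BBFJ,KLL} and the computer-assisted lower bound of Bianchini and Zizza \cite{BZ}. For a fire restricted to a half-plane it is $1$, by a theorem of Bressan and Wang \cite{BW}. The difficulty of the general case lies in the delaying arcs, which are eventually surrounded by the fire but slow it down. Such arcs do lower the required speed in a related problem for the $\ell_1$ metric \cite{KKKLS}.\\

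In this paper we prove Conjecture~\ref{conj} in the following quantitative form. Since no regularity is assumed, $|R(t)|$ denotes the inner Lebesgue measure of $R(t)$.

\begin{theo}\label{main}
Let $A\subset\R^2$ be a bounded open set which contains an open disc of radius $r>0$.
\begin{enumerate}
\item For every strategy of speed $\sigma\in[0,2]$ and every $t\ge0$,
$$
|R(t)|^{\frac12}\ \ge\ |rB_2^2|^{\frac12}+c(\sigma)\,|tB_2^2|^{\frac12},
\qquad\mbox{where}\quad c(\sigma)=\frac{1+\sqrt{9-4\sigma}}{4}\ge\frac12 .
$$
\item A strategy of speed $\sigma$ which blocks the fire exists if and only if $\sigma>2$.
\end{enumerate}
\end{theo}

The second assertion follows from the first one and from Bressan's construction for $\sigma>2$. The first one may be compared with the bound $|R(t)|>(2-\sigma)t^2/4$, obtained in \cite{BT} for $\sigma<2$ under an additional hypothesis on delaying arcs.\\

Our argument resembles in part the method by which Fradelizi and Marsiglietti \cite{FM} proved that $t\mapsto|A+tB_2^2|^{1/2}$ is concave for connected compact sets $A\subset\R^2$. They reduce to a finite configuration, control the variation of the perimeter by the total turning of the boundary through an inequality of Fiala \cite{F}, and then use the isoperimetric inequality to obtain a differential inequality for the area. We borrow the idea of relating length to turning, with two changes.

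The first change is needed because Fiala's inequality is an upper bound: length is lost wherever two parts of the boundary collide. We therefore follow only a part of the fire, chosen so that no collision occurs. It lies on a closed polygon, whose edges are live (carrying fire) or dead. The second change is to account for the length separately in each normal direction. We write the live length in a direction, minus the dead length in the opposite direction, as a discrete version of $p''+p$ for a function $p$ on the circle. At a positive minimum of $p$ one has $p''+p>0$, so there is fire facing that direction, and advancing it raises $p$ at unit speed. On the other hand, a barrier of length $\ell$ lowers $p$ by at most $\ell/2$. Thus $p$ remains positive when $\sigma\le2$.

Two other ingredients have precedents. Fronts which advance only when they carry fire were used by Feldheim and Hod \cite{FH} for the firefighter problem on the square grid. The condition by which we exclude collisions is a polygonal form of the close-to-convexity of Kaplan \cite{K}.\\

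Section 2 introduces the polygonal fronts and their properties, and does not involve the barrier. Section 3 contains the proof of Theorem~\ref{main}. Section 4 gives some consequences and discusses the value of $c(2)$.

\section{Polygonal fronts and links with support functions}

We fix an integer $q\ge2$ and set
$$
m=4q,\qquad \delta=\frac{2\pi}{m},\qquad \kappa=\frac1{\cos\delta},\qquad u_j=(\cos j\delta,\sin j\delta)\quad\mbox{for } j\in\Z/m\Z .
$$
Thus $1<\kappa^2\le2$. An oriented segment has \textit{type} $j$ if its direction is $u_{j+q}$. This is the direction of a side with outer normal $u_j$ in a convex polygon described counterclockwise.

A \textit{front} is a closed oriented polygonal curve $X$ with finitely many edges, each marked \textit{live} or \textit{dead}, together with a decomposition of $X$ into consecutive arcs $C_0,\dots,C_{m-1}$, such that
\begin{itemize}
\item every live edge of $C_j$ has type $j$;
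\item every dead edge of $C_j$ has one of the types $j-q,\,j-q+1,\dots,\,j+q$.
\end{itemize}
The curve need not be simple, and edges may be subdivided at will. Points and lengths on $X$ refer to its parametrization by arc length. We denote by $f_j$ the total length of the live edges of type $j$, and by $d_j$ the total length of the dead edges of type $j$.

Our first front will be the counterclockwise boundary of a regular polygon
$$
P=\{x\in\R^2\,;\ \langle x,u_j\rangle\le\rho_0\mbox{ for all }j\},\qquad \rho_0>0,
$$
where all sides are live and $C_j$ is the side with outer normal $u_j$.

\subsection{Two operations on fronts}

The first operation is the \textit{extinction} of a live segment: we mark it as dead and change nothing else. The result is again a front.

The second operation is the \textit{push} of an arc $C_j$. It depends on a step $h>0$, which is fixed in this section, and it is allowed when
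\begin{equation}\label{long}
f_j>\frac{2h}{\sin\delta}.
\end{equation}
Let $x:[0,l]\to\R^2$ be the parametrization of $C_j$ by arc length, and let $\la(s)$ be the live length in $[0,s]$. Define
\begin{align*}
\alpha(s)&=\la(s)\tan\delta+\big(\mbox{length of type $j+q$ in }[0,s]\big),\\
\beta(s)&=(f_j-\la(s))\tan\delta+\big(\mbox{length of type $j-q$ in }[s,l]\big),\\
\psi(s)&=\min\{\alpha(s),\beta(s),h\}.
\end{align*}
These functions are continuous and piecewise affine, $\alpha$ is non-decreasing, $\beta$ is non-increasing and $\alpha(0)=\beta(l)=0$. By (\ref{long}),
\begin{equation}\label{sum}
\alpha+\beta\ge f_j\tan\delta>2\kappa h>2h .
\end{equation}
Let $s_1$ be the first point where $\alpha=h$ and let $s_2$ be the last point where $\beta=h$. It follows from (\ref{sum}) that $s_1<s_2$, and that $\psi$ equals $\alpha$ on $[0,s_1]$, $h$ on $[s_1,s_2]$ and $\beta$ on $[s_2,l]$. We subdivide $C_j$ at $s_1$ and $s_2$ and replace it by the arc
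$$
s\mapsto x(s)+\psi(s)u_j ,
$$
which has the same endpoints. The edges keep their marks and are transformed as follows.
\begin{itemize}
\item On $[0,s_1]$, a live edge acquires the type $j-1$ and its length is multiplied by $\kappa$, because $u_{j+q}+(\tan\delta)u_j=\kappa u_{j+q-1}$. An edge of type $j+q$ has direction $-u_j$, so it collapses to a point, and we erase it. The other edges are translated. We attach this part to the end of $C_{j-1}$.
\item On $[s_1,s_2]$, all edges are translated by $hu_j$. This part is the new $C_j$.
\item On $[s_2,l]$, a live edge acquires the type $j+1$ and its length is multiplied by $\kappa$. The edges of type $j-q$ collapse and are erased, and the other edges are translated. We attach this part to the beginning of $C_{j+1}$.
\end{itemize}
Among the types allowed for dead edges in $C_j$, only $j+q$ is forbidden in $C_{j-1}$ and only $j-q$ is forbidden in $C_{j+1}$. These are the edges which were erased, so the result is a front. Note that the push of $C_j$ does not decrease $f_i$ for $i\ne j$.

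If $I=x([s',s''])$ is a live edge of $C_j$, after the subdivision, its \textit{trace} in the push is the set
$$
\{x(s)+vu_j\,;\ s'<s<s'',\ 0<v\le\psi(s)\}.
$$
Since $\psi$ is affine and positive on $(s',s'')$, the trace is a non-degenerate trapezoid or triangle with a part of its boundary removed.

The next proposition will ensure that each piece of the barrier is met at most once. We write $w_X$ for the winding number of a closed polygonal curve $X$; it is defined almost everywhere in the plane.

\begin{prop}\label{disjoint}
Let $X$ be a front obtained from $\partial P$ by finitely many pushes and extinctions. Then $P$ and the traces of all live edges in all these pushes are pairwise disjoint. If $U$ denotes the union of these sets, then $w_X\ge\one_U$ almost everywhere.
\end{prop}

\begin{proof}
Every edge $[y,z]$ of $C_j$ satisfies $\langle z-y,u_{j+q}\rangle\ge0$. Hence, for $v,v'\ge0$, the quadrilateral with successive vertices
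\begin{equation}\label{quad}
y,\quad y+vu_j,\quad z+v'u_j,\quad z
\end{equation}
is convex and positively oriented, or has area zero. In a push, the new curve minus the old one is a sum of boundaries of such quadrilaterals, one for each edge of $C_j$. So the winding number increases almost everywhere by the sum of their indicator functions. An extinction does not change the curve. By induction, $w_X\ge\one_U$ almost everywhere.

For a live edge $I$ of $C_j$, with relative interior $I^\circ$, consider the open half-strip $H(I)=I^\circ+(0,+\infty)u_j$. We claim that every front $X$ satisfies
\begin{equation}\label{winding}
w_X+\sum_{I\ \mathrm{live}}\one_{H(I)}\le1\qquad\mbox{almost everywhere.}
\end{equation}
Let $z_j$ be the point where $C_j$ ends and $C_{j+1}$ begins. For an integer $n\ge1$, form a closed curve $Y_n$ by translating each $C_j$ by $nu_j$ and joining $z_j+nu_j$ to $z_j+nu_{j+1}$ by a segment. Then $Y_n-X$ is the sum of the boundaries of the parallelograms (\ref{quad}) with $v=v'=n$ and of the positively oriented triangles $(z_j,\,z_j+nu_j,\,z_j+nu_{j+1})$. Therefore, almost everywhere,
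$$
w_X+\sum_j\ \sum_{I\subset C_j\ \mathrm{live}}\one_{I^\circ+(0,n)u_j}\le w_{Y_n}.
$$
As $n\to+\infty$, the curves $Y_n/n$, suitably parametrized, converge uniformly to the polygon with vertices $u_0,\dots,u_{m-1}$, described once. Thus $w_{Y_n}=1$ on any given bounded set when $n$ is large, and (\ref{winding}) follows.

Now apply (\ref{winding}) to the front just before a push, together with the first part of the proof. The half-strips $H(I)$ meet each other, the polygon $P$ and the earlier traces in sets of area zero. The half-strips are open, and each of the other sets is contained in the closure of its interior, so these intersections are empty. The trace of $I$ in the coming push is contained in $H(I)$, and the disjointness follows by induction.
\end{proof}

A \textit{round} is the following sequence of operations. Given a front, let $J$ be the set of indices which satisfy (\ref{long}), and push each arc $C_j$, $j\in J$, exactly once, in any order. This is possible, since $f_j$ does not decrease before $C_j$ is pushed. If we leave aside the finitely many points which are vertices at some stage, a round induces a piecewise affine bijection between the live parts of the two fronts. So we can follow each live point during the round.

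\begin{prop}\label{speed}
During a round, each live point is moved at most twice and travels a total distance at most $\kappa h$. In particular, between any two stages of the round, live lengths are multiplied by factors in $[1,\kappa^2]$.
\end{prop}

\begin{proof}
Consider a live point which is first moved in the push of $C_j$, where it has the parameter $s$. If $s_1<s<s_2$, it moves by $h$ and stays in $C_j$, so it does not move again. The two other cases are symmetric, and we assume that $s>s_2$. The point moves by $\beta(s)\le h$ and enters $C_{j+1}$. We are done unless $C_{j+1}$ is pushed later in the round. In that case, let $\tilde\alpha$ and $\tilde\beta$ be the values at our point of the functions which define this second push.

When $C_{j+1}$ is pushed, it begins with the image of $[s_2,l]$, because no other push changes its beginning. This image contains no edge of type $j+1+q$. The live length in $[s_2,s]$ was at most $(h-\beta(s))\cot\delta$, and it has been multiplied by $\kappa$. Hence
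$$
\tilde\alpha\le\kappa\,(h-\beta(s)),
$$
and the two displacements add up to at most $\beta(s)+\tilde\alpha\le\kappa h$. Moreover, (\ref{sum}) gives $\tilde\beta>2\kappa h-\tilde\alpha>h$, so the point is not transferred to $C_{j+2}$. It ends in $C_j$ or in $C_{j+1}$, and neither arc is pushed again. Finally, each move multiplies live lengths by $1$ or by $\kappa$.
\end{proof}

\subsection{Links with support functions}

For $p:\Z/m\Z\to\R$ we set
$$
(\Delta p)_j=\frac{p_{j-1}+p_{j+1}-2p_j\cos\delta}{\sin\delta}.
$$
This is the classical polygonal form of the operator $p\mapsto p''+p$. It maps the support numbers of a convex polygon with normals $u_j$ to the lengths of its sides. It vanishes on the sequences $\cos j\delta$ and $\sin j\delta$, and
\begin{equation}\label{total}
\sum_j(\Delta p)_j=2\tan\frac\delta2\ \sum_jp_j .
\end{equation}
We say that $p$ is a \textit{potential} of a front if
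\begin{equation}\label{potential}
(\Delta p)_j=f_j-d_{j+2q}\qquad\mbox{for all }j .
\end{equation}
For example, the sides of $P$ have length $2\rho_0\tan\frac\delta2$, so the constant $\rho_0$ is a potential of $\partial P$. In general a potential need not be the support function of a convex set.

\begin{prop}\label{update}
Let $p$ be a potential of a front.
\begin{enumerate}
\item After a push of $C_j$, the new front has a potential $\tilde p$ such that $\tilde p\ge p$ and $\tilde p_j=p_j+h$.
\item After the extinction of a segment of length $\ell$, the new front has a potential $\tilde p$ such that $\tilde p\ge p-\frac\ell2$.
\end{enumerate}
\end{prop}

\begin{proof}
1. We may assume that $j=0$. Let $a$ and $b$ be the lengths erased in $[0,s_1]$ and in $[s_2,l]$ respectively. Since $\alpha(s_1)=\beta(s_2)=h$, the live lengths in these intervals are $(h-a)\cot\delta$ and $(h-b)\cot\delta$. The push decreases $d_q$ by $a$ and $d_{-q}$ by $b$. Hence $f_i-d_{i+2q}$ changes only at five indices, by the following amounts:
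$$
\begin{array}{c|ccccc}
i&-q&-1&0&1&q\\ \hline
\rule{0pt}{20pt}\mbox{increment}&\ a\ &\dfrac{h-a}{\sin\delta}&-(2h-a-b)\cot\delta&\dfrac{h-b}{\sin\delta}&\ b\
\end{array}
$$
Define a non-negative sequence $g$ by
$$
g_0=h,\qquad g_{-i}=a\cos i\delta\quad\mbox{and}\quad g_i=b\cos i\delta\quad\mbox{for }1\le i\le q,
$$
and by $g_i=0$ at the other indices. Note that $g_q=g_{-q}=0$. We have
\begin{align*}
(\Delta g)_0&=\frac{(a+b-2h)\cos\delta}{\sin\delta},\\
(\Delta g)_1&=\frac{h+b\cos2\delta-2b\cos^2\delta}{\sin\delta}=\frac{h-b}{\sin\delta},\\
(\Delta g)_q&=\frac{b\cos((q-1)\delta)}{\sin\delta}=b ,
\end{align*}
and the same formulas hold at $-1$ and $-q$, with $a$ in place of $b$. At all other indices $\Delta g$ vanishes. So $\tilde p=p+g$ has the required properties.

2. If the segment has type $j$, then $f_i-d_{i+2q}$ decreases by $\ell$ for $i=j$ and for $i=j+2q$, and is unchanged otherwise. The sequence $g_i=\frac\ell2|\sin((i-j)\delta)|$ satisfies $(\Delta g)_i=\ell$ at these two indices and $(\Delta g)_i=0$ elsewhere. We take $\tilde p=p-g$.
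\end{proof}

\noindent
{\bf Remark.}
In the second part, $g$ is the support function of a centered segment of length $\ell$. The constant $2$ of Conjecture~\ref{conj} enters here, through the fact that this segment lies in the disc of radius $\ell/2$.\\

A round may leave many arcs unpushed. The following maximum principle shows that it nevertheless raises the minimum of the potential by a full step.

\begin{prop}\label{maximum}
Assume that a front has a potential $p\ge\rho$, where the constant $\rho$ satisfies $\rho(1-\cos\delta)\ge2h$. Then, after a round, the new front has a potential $\tilde p\ge\rho+h$.
\end{prop}

\begin{proof}
By Proposition~\ref{update}, the new front has a potential $\tilde p\ge p$ such that $\tilde p_j\ge p_j+h$ for all $j\in J$. Let $j\notin J$. Then (\ref{potential}) gives $(\Delta p)_j\le f_j\le2h/\sin\delta$, hence
$$
2p_j\cos\delta\ \ge\ p_{j-1}+p_{j+1}-2h\ \ge\ 2(\rho-h).
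$$
By assumption, $\rho-h\ge\rho\cos\delta+h\ge(\rho+h)\cos\delta$. So $p_j\ge\rho+h$ already held before the round.
\end{proof}

\section{The growth of the burned set}

We now prove the first assertion of Theorem~\ref{main}. Let $\Gamma$ be a strategy of speed $\sigma\in[0,2]$, and assume that $A$ contains the open disc of radius $r$ centered at the origin. Since $\H^1(\Gamma(0))=0$, the assertion is clear for $t=0$. We fix $T>0$ and prove it for $t=T$.

We shall use the following property of the burned set. Let $t<t'$ and $x\in R(t)$.

\paragraph*{Property ($\star$)}
If a polygonal path of length at most $t'-t$ starts from $x$ and does not meet $\Gamma(t')$ after its starting point, then it is contained in $R(t')$.\\

Indeed, some trajectory ends at $x$ at a time $s\le t$, and we may continue it along the path at unit speed. This is completed by time $t'$, and $\Gamma(\tau)\subset\Gamma(t')$ for $\tau\le t'$.

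\subsection{Following the fire}

Let $0<\eps<r/4$. We first choose $m=4q\ge8$ so large that
\begin{equation}\label{choicem}
\kappa(r-\eps)<r\qquad\mbox{and}\qquad(\kappa^3-1)T\le\frac\eps2 .
\end{equation}
We then choose an integer $N$ so large that the step $h=T/(\kappa N)$ satisfies
\begin{equation}\label{choiceN}
4h\le r(1-\cos\delta)\qquad\mbox{and}\qquad\Big(\pi+\frac{2m}{\sin\delta}\Big)h\le\pi\eps .
\end{equation}
We set $\eta=\eps/(3N)$ and $t_k=\kappa kh$, so that $t_N=T$.

We construct fronts $X_0,\dots,X_N$ such that
\begin{equation}\label{burning}
\mbox{the live points of $X_k$ outside $R(t_k)$ have outer measure at most $\eta$.}
\end{equation}
Let $X_0=\partial P$ with $\rho_0=r-\eps$. By (\ref{choicem}) we have $P\subset A$. So $P\setminus\Gamma(0)\subset R(0)$, and (\ref{burning}) holds for $k=0$.

Given $X_{k-1}$, we perform a round, and we denote by $S_k$ the union of the traces in this round. Call a live point \textit{bad} if it was outside $R(t_{k-1})$ at the beginning of the round, or if one of its moves meets $\Gamma(t_k)$ after the starting point of that move. The finitely many points left aside in the round are also called bad. By Proposition~\ref{speed} and Property ($\star$), the whole path of any other live point is contained in $R(t_k)$.

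Let $S$ be the trace of a live edge $I$ in one of the pushes. The points of $I$ which meet $\Gamma(t_k)$ in this move form the orthogonal projection of $\Gamma(t_k)\cap S$ onto $I$. Their outer measure is thus at most $\H^1(\Gamma(t_k)\cap S)$. The traces are disjoint Borel sets by Proposition~\ref{disjoint}, and $B\mapsto\H^1(E\cap B)$ is additive on Borel sets for every $E\subset\R^2$. By Proposition~\ref{speed} and (\ref{burning}), the bad points have, at the end of the round, outer measure at most
$$
\kappa^2\big(\eta+\H^1(\Gamma(t_k)\cap S_k)\big).
$$
Since $\kappa^2\le2$, they are contained in a countable union $O_k$ of disjoint live intervals, of total length
\begin{equation}\label{ell}
\ell_k\le\kappa^2\,\H^1(\Gamma(t_k)\cap S_k)+3\eta .
\end{equation}
We extinguish finitely many of these intervals, so that the remaining ones have total length at most $\eta$. The resulting front is $X_k$, and it satisfies (\ref{burning}).

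\begin{prop}\label{budget}
For $0\le k\le N$, the sum $D_k=\ell_1+\cdots+\ell_k$ satisfies $D_k\le\sigma kh+2\eps$.
\end{prop}

\begin{proof}
The sets $S_1,\dots,S_k$ are disjoint by Proposition~\ref{disjoint}, and $\Gamma(t_i)\subset\Gamma(t_k)$ for $i\le k$. Summing (\ref{ell}), we get
$$
D_k\le\kappa^2\H^1(\Gamma(t_k))+3N\eta\le\kappa^3\sigma kh+\eps .
$$
Since $\sigma kh\le2T$, the second condition in (\ref{choicem}) gives $(\kappa^3-1)\sigma kh\le\eps$.
\end{proof}

\subsection{The length of the live part}

Let $F_k$ and $G_k$ be the total live length and the total dead length of $X_k$, and let
$$
V_k=|P|+|S_1|+\cdots+|S_k| .
$$
We also set $\rho_k=r-\eps+kh-\frac12D_k$. By Proposition~\ref{budget}, and because $\sigma\le2$,
\begin{equation}\label{rho}
\rho_k\ \ge\ r-2\eps+\Big(1-\frac\sigma2\Big)kh\ \ge\ \frac r2 .
\end{equation}

\begin{prop}\label{live}
For $0\le k\le N$ one has $F_k\ge\pi\rho_k+\sqrt{\pi V_k}$.
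\end{prop}

\begin{proof}
We first show by induction that $X_k$ has a potential $p\ge\rho_k$. This is true for $k=0$. Assume it for some $k<N$. By (\ref{rho}) and (\ref{choiceN}) we have $\rho_k(1-\cos\delta)\ge2h$. So, by Proposition~\ref{maximum}, after the next round there is a potential bounded below by $\rho_k+h$. The extinctions which follow have total length at most $\ell_{k+1}$. By Proposition~\ref{update}, the front $X_{k+1}$ has a potential bounded below by $\rho_k+h-\frac12\ell_{k+1}=\rho_{k+1}$.

Summing (\ref{potential}) over $j$ and using (\ref{total}), we obtain
\begin{equation}\label{minus}
F_k-G_k\ \ge\ 2m\rho_k\tan\frac\delta2\ \ge\ 2\pi\rho_k .
\end{equation}
Next we use the isoperimetric inequality in its classical form for signed area (see \cite{O}): every closed polygonal curve $X$ of length $L$, simple or not, satisfies $L^2\ge4\pi\int w_X$. By Proposition~\ref{disjoint} we have $\int w_{X_k}\ge V_k$, hence
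\begin{equation}\label{plus}
F_k+G_k\ \ge\ 2\sqrt{\pi V_k}.
\end{equation}
It remains to add (\ref{minus}) and (\ref{plus}).
\end{proof}

\subsection{The area}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $k<N$, and let $f_0,\dots,f_{m-1}$ be the live lengths of $X_k$. If $C_j$ is pushed in the next round, then a live length at least $f_j-2h\cot\delta$ is translated by $hu_j$. The traces in this push therefore have total area at least $h(f_j-2h/\sin\delta)$. If $C_j$ is not pushed, this last quantity is not positive. Summing over $j$ and using Proposition~\ref{live}, we get
\begin{equation}\label{growth}
V_{k+1}\ \ge\ V_k+h\big(\pi\rho_k+\sqrt{\pi V_k}\big)-\frac{2mh^2}{\sin\delta}.
\end{equation}

The number $c=c(\sigma)$ satisfies $\frac12\le c\le1$ and $2c^2=c+1-\frac\sigma2$. Set $a_k=r-3\eps+ckh>0$. By (\ref{rho}),
$$
\rho_k+a_k\ \ge\ 2a_0+2c^2kh+\eps\ \ge\ 2ca_k+\eps .
$$
We claim that $V_k\ge\pi a_k^2$ for all $k\le N$. This holds for $k=0$, since $P$ contains a disc of radius $r-\eps$. If it holds for $k$, then (\ref{growth}) and (\ref{choiceN}) give
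$$
V_{k+1}\ \ge\ \pi a_k^2+2\pi ca_kh+\pi\eps h-\frac{2mh^2}{\sin\delta}\ \ge\ \pi\big(a_k^2+2ca_kh+h^2\big)\ \ge\ \pi a_{k+1}^2 .
$$

Finally we compare $V_N$ with $|R(T)|$. Every point of $S_k$ lies on the path of a live point, and it belongs to $R(T)$ unless this live point ends the round in $O_k$. By Proposition~\ref{speed}, each point which ends in $O_k$ has moved at most twice, each time by at most $h$, and live lengths have not decreased during the round. The paths of these points thus cover a Borel set of area at most $2h\ell_k$. Almost all of $P$ lies in $R(T)$, and the sets $P,S_1,\dots,S_N$ are disjoint. With Proposition~\ref{budget} we obtain
$$
|R(T)|\ \ge\ V_N-2hD_N\ \ge\ \pi\Big(r-3\eps+\frac{cT}{\kappa}\Big)^2-4h(T+\eps).
$$
We let $N\to+\infty$, then $m\to+\infty$, and then $\eps\to0$. This gives $|R(T)|\ge\pi(r+cT)^2$, which is the first assertion.

In particular, $\bigcup_{t\ge0}R(t)$ is unbounded whenever $\sigma\le2$. Together with the existence of blocking strategies for $\sigma>2$ \cite{B07}, this proves the second assertion.
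\end{proof}

\section{Further consequences}

In the general model of \cite{B07}, the trajectories solve a differential inclusion $\dot x\in\Phi(x)$. Suppose that $\Phi(x)\supset vB_2^2$ for some $v>0$ and all $x$. Then every $v$-Lipschitz path is a solution. After a change of the unit of time, Theorem~\ref{main} shows that no strategy of speed at most $2v$ blocks such a fire.

The theorem also gives a quantitative form of the lower bound of Bressan and Wang \cite{BW}. Suppose that $A$, the barrier and the trajectories are restricted to the half-plane $\{x_2\ge0\}$, and that the speed is $\sigma\le1$. The barrier together with its mirror image is a strategy of speed $2\sigma$ in the plane. The map $(x_1,x_2)\mapsto(x_1,|x_2|)$ sends the trajectories of this symmetric strategy to trajectories of the original one, and it divides areas by at most $2$. So the area burned in the half-plane at time $t$ is at least $\frac\pi2(r+c(2\sigma)t)^2$.\\

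\noindent
{\bf Remark.}
The range $\sigma\le2$ in Theorem~\ref{main} is optimal, and the inequality is an equality when $\sigma=0$, there is no barrier and $A$ is the disc. We do not claim that $c(\sigma)$ is optimal for $\sigma>0$. For $\sigma=2$ it cannot be replaced by a number larger than $1/\sqrt2$. Indeed, let $A$ be the open disc of radius $r$ centered at the origin, let $0<\theta<\pi/2$ and let $d>r/\sin\theta$. Starting from $(0,-d)$, build the two half-lines with directions $(\pm\cos\theta,-\sin\theta)$, each at unit speed. The points built at time $s$ have norm at least $s+d\sin\theta>s+r$, so they are in place before the fire can arrive. A sector of angle $\pi-2\theta$ is thus protected, and $\limsup_{t\to+\infty}|R(t)|/t^2\le\frac\pi2+\theta$. We leave open whether the best constant for $\sigma=2$ is $1/\sqrt2$.

\end{document}
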